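\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\So}{\mathcal S_0}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Boojum cores in Landau--de Gennes energy]{Boojum Cores in Landau--de Gennes Energy:\\ Virtual Hedgehogs and Handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

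\begin{abstract}
We describe the inside of a boojum for global minimizers of the three-dimensional Landau--de Gennes energy with Fournier--Galatola planar degenerate anchoring. The domain is arbitrary and no symmetry is imposed. Let $L$ be the coherence length and $\ell$ the anchoring length. We first prove that, as both tend to zero, minimizers converge uniformly up to the boundary away from the singularities of the limiting harmonic map, and that each boojum has one core of radius $O(\max\{L,\ell\})$. We then study the core in the two opposite regimes. If $L\ll\ell$, it contains no disclination and converges to an explicit profile, the field of a hedgehog placed outside the sample. This follows from a Liouville theorem for harmonic maps on a half-space with Rapini--Papoular anchoring. If $\ell\ll L$, every boojum splits into surface defects of index $\pm\frac12$, at mutual distances of order $L$, which are joined through the bulk by disclination arcs. This confirms the boojums with handles found in numerical simulations. In particular, under strong anchoring no minimizer in a ball is axially symmetric, whatever the size of the ball.
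\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A boojum is a point defect of a nematic liquid crystal that sits on the wall of the sample. A director theory sees it as a singular point. In the Landau--de Gennes (LdG) theory it has a core of positive size, and that core is the subject of this article.

\subsection{Motivation and related works}
An interior hedgehog can open into a disclination ring or a segment. Such cores have been analyzed rigorously in \cite{Y20,TY23,DMP21}. For boojums, whose topological theory goes back to Volovik--Lavrentovich \cite{VL83}, the corresponding picture comes from the physics literature. Tasinkevych--Silvestre--Telo da Gama \cite{TST12} minimized the LdG energy with the surface potential of Fournier--Galatola \cite{FG05} numerically and found single, double and split cores. In a split core, the boojum breaks into surface defects of half-integer index connected by a disclination half-loop. Liu--Senyuk--Tasinkevych--Smalyukh \cite{LSTS13} named these objects boojums with handles. They associate them with strong anchoring, and unsplit cores with weaker anchoring.

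The rigorous theory of this model was started by Tai--Yu \cite{TY26}. They proved that LdG minimizers converge in $H^1$, in the large-body limit, to a minimizing harmonic map with tangential boundary values, and they showed that its boundary tangent maps are half hedgehogs. Bronsard--Colinet--Stantejsky \cite{BCS25} studied the limiting problem in the ball. These results concern the region outside the core. Cores of boojums have been studied for thin films by Alama--Bronsard--Golovaty \cite{ABG20}, and by Huang--Yu \cite{HY26} for a non-degenerate anchoring within an axially symmetric class. Uniform convergence of LdG minimizers is known in the interior \cite{MZ10}, and up to the boundary for Dirichlet data or a fixed surface energy \cite{NZ13,CLR18,CL22}. Here the surface energy is itself singularly scaled, and its zero set is a circle.

For weak anchoring, physicists often describe a boojum by a virtual singularity outside the sample. In two dimensions this description is exact \cite{RB95}, and on a half-plane the profile is unique by Toland's theorem on the Peierls--Nabarro equation \cite{T97}. In three dimensions it has been used as a variational ansatz \cite{PS04}. We prove that it is exact and unique on a half-space in three dimensions as well. This is a boundary counterpart of the theorem of Millot--Pisante \cite{MP10} on entire Ginzburg--Landau minimizers.

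\subsection{Model setting and main results}
Let $\Omega\subset\R^3$ be a bounded smooth domain of any topology, with outer normal $\nu$. Let $\So$ be the space of symmetric traceless $3\times3$ matrices. We fix \emph{material constants} $a\in\R$ and $b,c,s_1,s_2>0$ with $b^2>27ac$, and put
\begin{align*}
f_B(Q)&=\frac a2|Q|^2-\frac b3\tr Q^3+\frac c4|Q|^4-\mathrm{const},\qquad s_0=\frac{b+\sqrt{b^2-24ac}}{4c},\\
f_S(x,Q)&=s_1\Big|Q\nu(x)+\frac{s_0}3\nu(x)\Big|^2+s_2\Big(|Q|^2-\frac23s_0^2\Big)^2,
\end{align*}
where the constant is chosen so that $\min f_B=0$. For $L,\ell>0$ we consider global minimizers in $H^1(\Omega;\So)$ of
\begin{equation}\label{energy}
\E_{L,\ell}(Q)=\int_\Omega\Big(\frac12|\nabla Q|^2+\frac1{L^2}f_B(Q)\Big)+\frac1\ell\int_{\p\Omega}f_S(x,Q).
\end{equation}
For $\ell=L$ this is the energy of \cite{TY26}. Taking $\ell=L/\sigma$ multiplies the anchoring coefficients $s_1,s_2$ of that energy by $\sigma$.

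Write $U(n)=s_0(n\otimes n-\frac13\mathbf I_3)$. The potentials $f_B$ and $f_S(x,\cdot)$ vanish exactly on
\[
\N=U(\Sph^2)\qquad\text{and}\qquad \M_x=U(\Sph^2\cap T_x\p\Omega),
\]
respectively. If $\lambda_1\ge\lambda_2\ge\lambda_3$ are the eigenvalues of $Q$, the \emph{director} is the eigenline of $\lambda_1$. It is defined outside the \emph{disclination set}
\[
\mathscr D(Q)=\{x\in\overline\Omega:\lambda_1(x)=\lambda_2(x)\}.
\]
Fix $\eta_0>0$ so small that any tensor within $3\eta_0$ of $U(n)$ has a director making an angle less than $\pi/4$ with $n$. If $Q(x)$ is within $\eta_0$ of $\M_x$ along a small circle in $\p\Omega$, its director projects to a tangent line field. This line field has an \emph{index} in $\frac12\mathbb Z$ on the circle.

Three families of maps on $\R^3_+=\{x_3>0\}$ will appear. Let $\mathbb G=\mathrm O(2)\times\mathrm O(1)\subset \mathrm O(3)$.
\begin{itemize}
\item A \emph{half hedgehog} is a map $U(Ax/|x|)$ with $A\in\mathbb G$. Its boundary index is $\pm1$.
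\item A \emph{virtual hedgehog} is a map $U\big(A(x-\xi)/|x-\xi|\big)$ with $A\in\mathbb G$ and $\xi_3=-1/s_1$. It is smooth on $\overline{\R^3_+}$.
\item A \emph{foot} is a map
\begin{equation}\label{foot}
-\frac12U(e_3)+\frac{s_0}2\begin{pmatrix}w_1&w_2&0\\ w_2&-w_1&0\\0&0&0\end{pmatrix},\qquad w=\frac{A'x'}{|x|+x_3},\quad A'\in\mathrm O(2),
\end{equation}
where $x'=(x_1,x_2)$. Its boundary index is $\pm\frac12$. It has $\lambda_1-\lambda_2=s_0|w|$, so its disclination set is the vertical half-axis.
\end{itemize}
For $y\in\p\Omega$, let $Q_{y,r}$ be the map obtained by flattening the boundary at $y$ and magnifying by $1/r$; see \eqref{rescaled}. We say that $Q$ is \emph{$\eta$-close} to a map $H$ at $(y,r)$ if $|Q_{y,r}-H|\le\eta$ on $\mathbb A=\{\frac14\le|x|\le4,\ x_3\ge0\}$.

\begin{thm}[\bf Size of the core]\label{thm:core}
Let $0<\eta\le\eta_0$. There are $R>1$, depending only on $\eta$ and the material constants, and $r_0>0$, depending also on $\Omega$, with the following property. Suppose that $\varrho:=\max\{L,\ell\}\le r_0/(10R)$, and let $Q$ minimize $\E_{L,\ell}$. Then there is a finite set $Z\subset\p\Omega$, with mutual distances at least $r_0$, such that:
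\begin{itemize}
\item[(1).] Outside the cores $B_{R\varrho}(z)$, $z\in Z$, we have $\dist(Q(x),\N)\le\eta$ in the collar $\{\dist(x,\p\Omega)\le r_0\}$, and $\dist(Q(x),\M_x)\le\eta$ on $\p\Omega$.
\item[(2).] For $z\in Z$ and $R\varrho\le r\le r_0$, the map $Q$ is $\eta$-close to a half hedgehog at $(z,r)$.
\item[(3).] If $L,\ell\to0$, then along a subsequence $Q$ converges in $H^1$ to a minimizer $Q^*$ of the Dirichlet energy among $\N$-valued maps with trace in $\M_x$. The convergence is uniform on compact subsets of $\overline\Omega$ that avoid the singular set of $Q^*$, and $Z$ converges to the set of boundary singularities of $Q^*$.
\end{itemize}
\end{thm}

In the next two theorems $\eta,R,r_0,Q,Z$ are as in Theorem \ref{thm:core}, and its hypothesis is in force.

\begin{thm}[\bf Weak anchoring: virtual hedgehogs]\label{thm:weak}\leavevmode
\begin{itemize}
\item[(1).] Let $u\in H^1_{\rm loc}(\overline{\R^3_+};\Sph^2)$ be nonconstant, with energy
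\[
\int_{\R^3_+}|\nabla u|^2+s_1\int_{\p\R^3_+}u_3^2
\]
of order $O(r)$ in $B_r$ as $r\to\infty$. Then $u$ minimizes this energy under compactly supported perturbations in $\overline{\R^3_+}$ if and only if
\[
u(x)=A\frac{x-\xi}{|x-\xi|}\qquad\text{for some $A\in\mathbb G$ and some $\xi$ with $\xi_3=-1/s_1$.}
\]
\item[(2).] For every $M\ge2R$ there is $\kappa>0$, depending only on $\eta$, $M$ and the material constants, with the following property. If $L\le\kappa\ell$ and $\ell\le\kappa r_0$, then for each $z\in Z$ there is a virtual hedgehog $V$, with $|\xi'|<R$, such that $|Q_{z,\ell}-V|\le\eta$ on $B_M^+$. In particular, $\dist(Q,\N)\le\eta$ in the whole collar, and the collar contains no disclination.
\end{itemize}
\end{thm}

\begin{thm}[\bf Strong anchoring: handles]\label{thm:strong}
There is $\delta\in(0,1)$, depending only on $\eta$ and the material constants, with the following property. If $\ell\le\delta L/(10R)$, then there is a finite set $X\subset\p\Omega\cap\bigcup_{z\in Z}B_{RL}(z)$, with mutual distances at least $\delta L$, such that:
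\begin{itemize}
\item[(1).] We have $\dist(Q(x),\M_x)\le\eta$ on $\p\Omega\setminus\bigcup_{p\in X}B_{R\ell}(p)$. For $p\in X$ and $R\ell\le r\le\delta L$, the map $Q$ is $\eta$-close to a foot at $(p,r)$. In particular, each $p$ has index $\pm\frac12$.
\item[(2).] Each core contains an even number of points of $X$. This number is at least $2$ and at most $C(R/\delta)^2$, where $C$ is universal.
\item[(3).] In the shell $\{R\ell\le|x-p|\le\delta L\}$, the set $\mathscr D(Q)$ is a single $C^1$ curve. Seen from $p$, it lies within an angle $\eta$ of the inner normal.
\item[(4).] For each $p\in X$ there are another point $q\in X$ in the same core and an arc in $\mathscr D(Q)\cap\Omega$, contained in that core, which joins $\p B_{R\ell}(p)$ to $\p B_{R\ell}(q)$.
\end{itemize}
\end{thm}

The splitting is not confined to large bodies. Call $Q$ \emph{axially symmetric} if $Q(Ox)=OQ(x)O^\top$ for all rotations $O$ about some axis.

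\begin{cor}[\bf Symmetry breaking]\label{cor:sym}
Let $\Omega$ be a domain of revolution with a boundary component diffeomorphic to $\Sph^2$, for example a ball. There is $\delta_\Omega>0$ such that, for every $L>0$ and every $\ell\le\delta_\Omega\min\{L,1\}$, no minimizer of $\E_{L,\ell}$ is axially symmetric.
\end{cor}

For $\ell=L/\sigma$ and small $L$, Theorem \ref{thm:weak} applies when $\sigma$ is below a threshold, and Theorem \ref{thm:strong} applies when $\sigma$ is above another. Both thresholds are independent of $\Omega$. So the topology of the core changes with the anchoring strength, although the limiting variational problem does not. We do not locate the transition. Simulations show exactly two feet per boojum under strong anchoring; we prove only the bounds in Item (2) of Theorem \ref{thm:strong}.

\subsection{Challenges and main ideas of the proofs}\leavevmode

\smallskip\noindent\textit{Challenge 1}: There are two singular parameters, and their ratio is arbitrary. We need compactness and small-energy regularity uniformly in both. We obtain them from one extension proposition of Luckhaus type \cite{L88}, whose interpolation respects both zero sets at once. Related constructions appear in \cite{DG96} for free boundaries and in \cite{CL22} for a bulk potential. The linearized equation needed for regularity is derived from the rotational symmetries of the potentials.

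\smallskip\noindent\textit{Challenge 2}: The weak anchoring problem is not convex, its solutions have infinite energy, and their centers are unknown. We combine the conservation laws for dilation and vertical translation with the null Lagrangian of Lin \cite{L87}. The boundary terms then form a perfect square, which gives a translation-invariant identity
\[
\text{(bulk square)}+\text{(boundary square)}=\text{flux at infinity}.
\]
The flux vanishes if $u$ approaches its tangent cone at the rate $o(r^{-1/2})$. We prove this rate by an area bound on hemispheres.

\smallskip\noindent\textit{Challenge 3}: Topology forces a total index of $\pm1$ in a core, but it does not force splitting. The mechanism is a change of target. At scales $r\gg L$ the order parameter takes values in $\N\cong\mathbb{RP}^2$, where finite energy permits only integer indices. At scales $\ell\ll r\ll L$ it is an unconstrained harmonic function whose boundary values lie on a circle. A boojum winds twice around this circle. By a theorem of Millot--Pegon \cite{MP20}, a minimizing singularity can wind only once. Since in each of the two ranges all singular cones have the same energy density, we can follow a defect through every intermediate scale.

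\subsection{Notations}
\begin{itemize}
\item[(1).] We write $\Sigma=\{x_3=0\}$, $B_r^+=B_r\cap\R^3_+$, $S_r^+=\p B_r\cap\R^3_+$, $S^+=S_1^+$ and $D_r=B_r\cap\Sigma$.
\item[(2).] We write $\hat x=x/|x|$ and $x^\star=(x',-x_3)$. The operators $\nabla'$ and $\dv'$ act in $x'$. The symbols $\nabla_S$ and $\dv_S$ denote the tangential gradient and divergence on a sphere.
\item[(3).] $\E(Q;B)$ is the part of \eqref{energy} carried by $B\cap\overline\Omega$.
\item[(4).] Unless stated otherwise, constants depend only on the material constants. Subsequences are not relabeled.
\end{itemize}

\section{Minimizers and boundary flattening}

Let $g$ be the potential $f_S$ with $\nu=-e_3$, and let $\M=U(\Sph^2\cap\Sigma)$. The potential $f_B$ is invariant under conjugation by rotations, and $g$ under conjugation by rotations about $e_3$. Let $\mathcal W\subset\So$ be the plane of matrices displayed in \eqref{foot}. Then $\M$ is the circle $|w|=1$ in the affine plane $-\frac12U(e_3)+\mathcal W$.

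\begin{lem}\label{lem:pot}
There is $K>s_0$ such that $f_B$ and $g$ increase strictly along rays outside $\{|Q|\le K\}$. On bounded sets, $f_B$ is comparable to $\dist^2(\cdot,\N)$ and $g$ is comparable to $\dist^2(\cdot,\M)$. Moreover, for $f\in\{f_B,g\}$,
\begin{equation}\label{taylor}
|f(P)-f(Q)|\le C\sqrt{f(Q)}\,|P-Q|+C|P-Q|^2\qquad\text{on bounded sets.}
\end{equation}
\end{lem}
\begin{proof}
The quartic terms dominate at infinity. The zero set of $f_B$ is $\N$ by \cite{M10}. In the directions normal to $\N$, its Hessian has the positive eigenvalues $bs_0$, $bs_0$ and $\frac{s_0}3\sqrt{b^2-24ac}$. The function $g$ is comparable to $|\Xi_S|^2$, where
\[
\Xi_S(Q)=\Big(Qe_3+\frac{s_0}3e_3,\ |Q|^2-\frac23s_0^2\Big)\in\R^4 .
\]
The map $\Xi_S$ vanishes exactly on $\M$ and is a submersion there. Finally, \eqref{taylor} is Taylor's formula together with $|\nabla f|\le C\sqrt f$.
\end{proof}

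Consequently \emph{truncation}, meaning the nearest-point projection onto $\{|Q|\le K\}$, increases none of the three terms of the energy.

\begin{lem}\label{lem:min}
Minimizers of $\E_{L,\ell}$ exist. They are continuous on $\overline\Omega$ and real analytic in $\Omega$. They satisfy $|Q|\le K$ and $\E_{L,\ell}(Q)\le C_\Omega$, with $C_\Omega$ independent of $L$ and $\ell$.
\end{lem}
\begin{proof}
Existence follows from the direct method, and $|Q|\le K$ by truncation. Regularity up to the boundary is proved in \cite[Proposition 2.4]{TY26}, by an argument that does not use the topology of $\Omega$. Analyticity follows from \cite{M58}. For the energy bound, take a smooth vector field $Y$ on $\overline\Omega$ that is tangent to $\p\Omega$ and has finitely many zeros, all nondegenerate. Then $U(Y/|Y|)$ belongs to $H^1$, and both potentials vanish on it.
\end{proof}

For $y\in\p\Omega$, let $\Phi_y$ be Fermi coordinates centered at $y$. Thus $\Phi_y(te_3)=y-t\nu(y)$ and $D\Phi_y(0)\in\mathrm{SO}(3)$. Let $O_y$ be a smooth $\mathrm{SO}(3)$-valued frame with $O_y(0)=D\Phi_y(0)$ and $O_ye_3=-\nu\circ\Phi_y$ on $\Sigma$. Define
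\begin{equation}\label{rescaled}
Q_{y,r}(x)=O_y(rx)^\top Q(\Phi_y(rx))\,O_y(rx).
\end{equation}
We choose $r_\Omega\in(0,1]$ so that, for all $y$, the chart $\Phi_y$ is defined on $B^+_{10r_\Omega}$, its image contains $\Omega\cap B_{9r_\Omega}(y)$, and $|D^2\Phi_y|+|DO_y|\le c_0/r_\Omega$ there. Here $c_0$ is a small constant depending only on $K$.

For \emph{weights} $(\beta,\mu)\in[0,\infty]^2$, with the convention $\infty\cdot0=0$, the flat energy is
\[
F(Q;B)=\int_{B\cap\R^3_+}\Big(\frac12|\nabla Q|^2+\beta f_B(Q)\Big)+\mu\int_{B\cap\Sigma}g(Q),\qquad \Theta(r)=\frac1rF(Q;B_r).
\]
A map $Q$ of finite energy with $|Q|\le K$ is an \emph{$\omega$-minimizer} on $B_\rho^+$ if
\begin{equation}\label{almost}
F(Q;B_r)\le(1+\omega r)F(P;B_r)+\omega r^2
\end{equation}
whenever $r\le\rho$ and $P=Q$ on $S_r^+$. In that case $Q(t\,\cdot)$ is an $\omega t$-minimizer with weights $(\beta t^2,\mu t)$. An \emph{entire minimizer} is a $0$-minimizer on every $B_\rho^+$ for which $\sup_r\Theta(r)<\infty$.

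\begin{lem}\label{lem:flat}
If $Q$ minimizes $\E_{L,\ell}$ and $r\le r_\Omega$, then $Q_{y,r}$ is an $(r/r_\Omega)$-minimizer on $B^+_{r_\Omega/r}$ with weights $(r^2/L^2,\,r/\ell)$. Its energy $\Theta_y(r):=F(Q_{y,r};B_1)$ is at most a constant $\Lambda_\Omega$ independent of $y,r,L,\ell$.
\end{lem}
\begin{proof}
Let $|P|\le K$, let $t\le r_\Omega$, and let $B\subset\overline{B_t^+}$. On $B$ the metric differs from the Euclidean one by $O(c_0t/r_\Omega)$, and the frame contributes $O(c_0/r_\Omega)$ to the gradient. Young's inequality gives, for the weights $(L^{-2},\ell^{-1})$,
\begin{equation}\label{compare}
\big|\E(P;\Phi_y(B))-F(P_{y,1};B)\big|\le Cc_0\frac t{r_\Omega}\big(F(P_{y,1};B)+t\big).
\end{equation}
For small $c_0$ this yields \eqref{almost} with $\omega=1/r_\Omega$, first for competitors bounded by $K$ and then, by truncation, for all. Now rescale. The bound on $\Theta_y$ follows from Lemma \ref{lem:min} and the monotonicity formula in Lemma \ref{lem:mono}.
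\end{proof}

\section{An extension proposition}

For $v\in H^1(S^+;\So)$ and given weights, put
\[
G(v)=\int_{S^+}\big(|\nabla_Sv|^2+\beta f_B(v)\big)+\mu\int_{\p S^+}g(v).
\]

\begin{prop}\label{prop:ext}
There are $\ep_*,C>0$, independent of the weights, with the following property. Let $0<\lambda\le\frac14$, and let $v,w\in H^1(S^+;\So)$ be bounded by $K$. Put
\[
W=\lambda^{-2}\int_{S^+}|v-w|^2,\qquad \mathcal G=G(v)+G(w)+W.
\]
If $\mathcal G<\infty$ and $W\mathcal G\le\ep_*$, then there is $\phi\in H^1(B_1^+\setminus B_{1-\lambda};\So)$ such that $\phi=v$ and $\phi((1-\lambda)\,\cdot)=w$ on $S^+$, and
\[
F(\phi;B_1\setminus B_{1-\lambda})\le C\lambda\mathcal G.
\]
The same holds on the whole sphere, with the boundary terms omitted.
\end{prop}

\begin{proof}
\step{Step 1. Interpolation.} Let $\pi:\So\to\So$ be smooth and compactly supported, and equal to $U(\text{director of }Q)$ near $\N$. Define
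\[
\Gamma(p,q,t)=\pi\big((1-t)p+tq\big)+(1-t)(p-\pi(p))+t(q-\pi(q)),\qquad 0\le t\le1.
\]
Then $\Gamma(p,q,0)=p$ and $\Gamma(p,q,1)=q$. The map $\Gamma$ is Lipschitz in $(p,q)$, and $|\p_t\Gamma|\le C|p-q|$. If $p,q\in\N$ are close, then $\Gamma\in\N$. If $p,q\in\M$ are close, then $(1-t)p+tq$ has a horizontal director, so $\Gamma\in\M$. It follows that, for some $\eta_1>0$,
\begin{equation}\label{interp}
f(\Gamma(p,q,t))\le C\big(f(p)+f(q)\big)\qquad\text{if }|p|,|q|\le K,\quad|p-q|\le\eta_1,\quad f\in\{f_B,g\}.
\end{equation}
Indeed, if $p$ and $q$ are near the zero set of $f$, compare them with their nearest points in it and use Lemma \ref{lem:pot}. Otherwise the right side is bounded below.

\step{Step 2. The grid.} By a bi-Lipschitz map, identify $S^+$ with $[0,1]^2$ and the shell with $[0,1]^2\times[0,\lambda]$. The flat part of the shell becomes the lateral boundary. By Fubini's theorem we can choose interior horizontal and vertical lines, with spacings comparable to $\lambda$, which have the following properties. The precise representatives of $v$ and $w$ are $H^1$ on each line, and agree at its endpoints with the boundary traces. If $\mathcal L$ is the union of the lines and $\mathcal P$ the set of their endpoints, then
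\[
\lambda\int_{\mathcal L}h\le C\int_{[0,1]^2}h,\qquad \lambda\sum_{\mathcal P}\big(g(v)+g(w)\big)\le C\int_{\p[0,1]^2}\big(g(v)+g(w)\big),
\]
where $h$ is any of $|\nabla v|^2+|\nabla w|^2$, $|v-w|^2$ and $f_B(v)+f_B(w)$. On each edge $e$ of $\mathcal L$,
\[
\sup_e|v-w|^2\le\frac C\lambda\int_e|v-w|^2+2\|v-w\|_{L^2(e)}\|\nabla(v-w)\|_{L^2(e)}\le C\sqrt{W\mathcal G}.
\]
This is at most $\eta_1^2$ if $\ep_*$ is small. Set $\phi=v$ on the top, $\phi=w$ on the bottom, and $\phi(x,t)=\Gamma(w(x),v(x),t/\lambda)$ on $\mathcal L\times[0,\lambda]$.

\step{Step 3. Filling the cells.} Each cell is a box with sides comparable to $\lambda$. Call a face \emph{free} if it lies in the lateral boundary. So far $\phi$ is an $H^1$ map on the union of the other faces. Extend it $0$-homogeneously from one point of the cell. This point is the center of the cell if there is no free face, the center of the free face if there is one, and the midpoint of the common edge if there are two.

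The cell is a cone over its non-free faces. Hence the integrals of $|\nabla\phi|^2$ and $f_B(\phi)$ over the cell are at most $C\lambda$ times the corresponding integrals over those faces. Each free face is a cone over edges which lie in the top, in the bottom, or in $\mathcal P\times[0,\lambda]$. Hence the integral of $g(\phi)$ over it is at most $C\lambda$ times the integral over those edges. Summing over the cells and using Step 2 and \eqref{interp} gives the estimate.

On the whole sphere one uses the usual grid of \cite{L88}, and there are no free faces.
\end{proof}

\section{Compactness and partial regularity}

\begin{prop}[\bf Compactness]\label{prop:comp}
Let $Q_k$ be $\omega_k$-minimizers on $B_1^+$ with weights $(\beta_k,\mu_k)\to(\beta,\mu)\in[0,\infty]^2$, with $\omega_k\to0$, and with bounded energies $F_k(Q_k;B_1)$. Then a subsequence converges strongly in $H^1(B_r^+)$, for all $r<1$, to a $0$-minimizer $Q$ on $B_r^+$ with weights $(\beta,\mu)$. Moreover, $F_k(Q_k;B_r(x))\to F(Q;B_r(x))$ whenever $\overline{B_r(x)}\subset B_1$.
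\end{prop}
\begin{proof}
We may assume that $Q_k\to Q$ weakly in $H^1$, and strongly in $L^2(B_1^+)$, in $L^2(D_1)$, and in $L^2(S_\rho^+)$ for a.e.\ $\rho$. Each of the three terms of the energy is lower semicontinuous on open sets.

Let $r<1$, and let $P$ have finite limit energy and equal $Q$ outside $B_r$. We may assume $|P|\le K$. A potential with infinite limit weight vanishes on $P$, so $F_k(P;B_\rho)\to F(P;B_\rho)$. By Fatou's lemma there are $\rho\in(r,1)$ and a subsequence along which $Q_k(\rho\,\cdot)\to Q(\rho\,\cdot)$ in $L^2(S^+)$, while $G_k(Q_k(\rho\,\cdot))$ and $G_k(Q(\rho\,\cdot))$ stay bounded. Fix $\lambda$. For large $k$, Proposition \ref{prop:ext} joins $Q_k$ on $S_\rho^+$ to the map $P(\cdot/(1-\lambda))$ on $B^+_{(1-\lambda)\rho}$. Then \eqref{almost} gives
\[
F(Q;B_\rho)\le\liminf F_k(Q_k;B_\rho)\le\limsup F_k(Q_k;B_\rho)\le F(P;B_\rho)+C'\lambda,
\]
with $C'$ independent of $\lambda$. Letting $\lambda\to0$ proves minimality. The choice $P=Q$ gives convergence of the energy on $B_\rho$. Lower semicontinuity of each term, on a smaller ball and on its complement, now gives the remaining claims.
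\end{proof}

\begin{lem}[\bf Energy decay]\label{lem:decay}
There are $\ep_0,C_0>0$ and $\gamma\in(0,1)$, independent of the weights, such that every $\omega$-minimizer on $B_1^+$ with $\Theta(1)\le\ep_0$ satisfies
\[
\Theta(1/4)\le\gamma\,\Theta(1)+C_0\omega.
\]
The same holds, with $\omega=0$, for minimizers of the bulk energy on the whole ball.
\end{lem}
\begin{proof}
We treat the half ball. For the whole ball, omit everything that refers to $\Sigma$.

\step{Step 1. Normalization.} If the lemma fails, there are $\omega_k$-minimizers $Q_k$ with
\begin{equation}\label{fail}
\ep_k^2:=\Theta_k(1)\to0,\qquad \Theta_k(1/4)>(1-1/k)\ep_k^2+k\omega_k.
\end{equation}
Since $\Theta_k(1/4)\le4\ep_k^2$, we have $\ep_k>0$ and $\omega_k=o(\ep_k^2)$. Let $\mathcal A=B_1^+\setminus\overline{B_{1/4}}$ and $\mathcal A^0=D_1\setminus\overline{D_{1/4}}$. Lemma \ref{lem:mono} gives
\begin{equation}\label{small}
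\int_{\mathcal A}\big(|\p_rQ_k|^2+\beta_kf_B(Q_k)\big)+\mu_k\int_{\mathcal A^0}g(Q_k)=o(\ep_k^2).
\end{equation}
We may assume that each of the sequences $\beta_k$ and $\mu_k$ is bounded or tends to $\infty$. We may also assume that the mean $\overline Q_k$ of $Q_k$ on $\mathcal A$ converges to some $p$, and that $V_k=(Q_k-\overline Q_k)/\ep_k$ converges weakly in $H^1(\mathcal A)$ to some $V$. Then $V$ has mean zero and $\p_rV=0$. We will show that $V=0$.

\step{Step 2. Constraints on $V$.} If $\beta_k\to\infty$, then $p\in\N$ and we set $T=T_p\N$. Otherwise we set $T=\So$. If $\mu_k\to\infty$, then $p\in\M$ and we set $T'=T_p\M$. Otherwise we set $T'=T$.

Suppose $\beta_k\to\infty$, and let $\Xi_B(Q)=Q-\pi(Q)$. By \eqref{small}, $\Xi_B(Q_k)/\ep_k\to0$ in $L^2(\mathcal A)$. By Taylor's formula, $(\Xi_B(Q_k)-\Xi_B(\overline Q_k))/\ep_k\to D\Xi_B(p)V$ in $L^1(\mathcal A)$. So $D\Xi_B(p)V$ is constant, and it vanishes because $V$ has mean zero. Thus $V$ takes values in $T$. If $\mu_k\to\infty$, the same argument with $\Xi_S$ shows that $D\Xi_S(p)V$ is constant on $\mathcal A^0$. In all cases there is a constant $V_0\in T$ such that $V-V_0\in T'$ on $\mathcal A^0$.

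\step{Step 3. The equation for $V$.} Let $\zeta$ be a smooth function supported in $\{\frac14<|x|<1\}$, and let $\tau\in T$. Assume that $\tau\in T'$ or that $\zeta$ vanishes near $\Sigma$. Choose a one-parameter group $\Psi_t$ of isometries of $\So$, with generator $Y$ satisfying $Y(p)=\tau$, as follows.
\begin{itemize}
\item If $\mu_k\to\infty$ and $\zeta$ does not vanish near $\Sigma$, use conjugation by rotations about $e_3$.
\item In the other cases, use conjugation by rotations if $\beta_k\to\infty$, and translations if $\beta_k$ is bounded.
\end{itemize}
Set $P_k=\Psi_{t\ep_k\zeta}(Q_k)$. The potential terms with unbounded weight are unchanged. By \eqref{taylor} and \eqref{small}, those with bounded weight change by at most $o(\ep_k^2)+C't^2\ep_k^2$. Also
\[
|\nabla P_k|=|\nabla Q_k+t\ep_kY(Q_k)\otimes\nabla\zeta|.
\]
Insert $P_k$ in \eqref{almost}, divide by $\ep_k^2$, and let $k\to\infty$. This gives $0\le t\int\nabla V\cdot\nabla(\zeta\tau)+C't^2$ for all small $t$, so the integral vanishes.

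By density we may test with $\chi(|x|)(V-V_0)$, where $\chi\ge0$ is a cutoff supported in $(\frac14,1)$. Since $\p_rV=0$, we get $\int\chi|\nabla V|^2=0$. Hence $V=0$, and
\[
\|Q_k-\overline Q_k\|_{L^2(\mathcal A)}+\|Q_k-\overline Q_k\|_{L^2(\mathcal A^0)}=o(\ep_k).
\]

\step{Step 4. Comparison with a constant.} If $\mu_k\to\infty$, let $p_k$ be the point of $\M$ nearest to $\overline Q_k$. If $\mu_k$ is bounded and $\beta_k\to\infty$, let $p_k$ be the nearest point of $\N$. Otherwise let $p_k=\overline Q_k$. By \eqref{small}, Step 3 and Lemma \ref{lem:pot},
\[
|p_k-\overline Q_k|=o(\ep_k),\qquad \beta_kf_B(p_k)+\mu_kg(p_k)=o(\ep_k^2).
\]
Choose $\rho_k\in(\frac12,1)$ with $G_k(Q_k(\rho_k\,\cdot))\le C\ep_k^2$ and $\|Q_k-p_k\|_{L^2(S^+_{\rho_k})}=o(\ep_k)$. Join $Q_k$ on $S^+_{\rho_k}$ to the constant $p_k$ by Proposition \ref{prop:ext}. Then \eqref{almost} gives $\Theta_k(1/4)\le C\lambda\ep_k^2+o(\ep_k^2)$. For small $\lambda$ this contradicts \eqref{fail}.
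\end{proof}

\begin{prop}[\bf Partial regularity]\label{prop:reg}
There are $\ep_1,\alpha,C>0$ with the following property. Let $Q$ minimize $\E_{L,\ell}$, let $x\in\overline\Omega$, and let $r\le\ep_1r_\Omega$. If $\E(Q;B_r(x))\le\ep_1r$, then
\[
|Q(x^1)-Q(x^2)|\le C\big(|x^1-x^2|/r\big)^\alpha\qquad\text{for }x^1,x^2\in B_{r/8}(x)\cap\overline\Omega.
\]
The same holds for entire minimizers, with any weights and any $r>0$.
\end{prop}
\begin{proof}
If $\Theta(1)+\omega$ is small, iterating Lemma \ref{lem:decay} gives $\Theta(t)\le Ct^{2\alpha}(\Theta(1)+\omega)$ for $t\le1$, with some $\alpha\in(0,\frac12)$. Let $x^0\in B_{r/4}(x)\cap\overline\Omega$ and $h=\dist(x^0,\p\Omega)$. We claim that
\[
\E(Q;B_t(x^0))\le C\ep_1t\,(t/r)^{2\alpha}\qquad\text{for }t\le r/16.
\]
If $h\ge r/16$, this is the interior decay. Otherwise let $y$ be the boundary point nearest to $x^0$, and apply the boundary decay to $Q_{y,r/4}$. By \eqref{compare} and the inclusion $B_t(x^0)\subset B_{2t}(y)$, the claim follows for $t\ge h$. The interior decay in $B_h(x^0)$ gives it for $t<h$. Morrey's lemma completes the proof. The flat case is the same, with $\omega=0$.
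\end{proof}

We call $\xi$ a \emph{singular point} of an entire minimizer, or of the limit $Q^*$, if the energy in $B_t(\xi)$ divided by $t$ has a positive lower limit as $t\to0$. An entire minimizer is continuous near every other point.

\begin{lem}[\bf Blow-up limits]\label{lem:blow}
Let $Q^k$ minimize $\E_{L_k,\ell_k}$ in a domain $\Omega_k$, and let $y_k\in\p\Omega_k$. Suppose that $\Theta_{y_k}(r)\le\Lambda$ for $r\le r_k^*$, where $r_k^*\le r_{\Omega_k}$, and let $r_k/r_k^*\to0$. Then a subsequence of $Q^k_{y_k,r_k}$ converges to an entire minimizer with weights $\lim(r_k^2/L_k^2,\,r_k/\ell_k)$. The energies converge, and the convergence is uniform on compact subsets of $\overline{\R^3_+}$ that avoid the singular points of the limit.

The same holds for the rescalings $Q(y+r_k\,\cdot)$, $y\in\Sigma$, of an entire minimizer. If $r_k\to0$ or $r_k\to\infty$, the limit is $0$-homogeneous, and its density $\Theta$ is the limit of $r_k^{-1}F(Q;B_{r_k}(y))$.
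\end{lem}
\begin{proof}
Apply Lemma \ref{lem:flat} and Proposition \ref{prop:comp} on larger and larger half balls. Around a nonsingular point, the limit has small scaled energy on some ball. The same is then true of the approximating maps, so they are equicontinuous there by Proposition \ref{prop:reg}. In the last assertion the limit has constant $\Theta$ by Lemma \ref{lem:mono}. The same lemma then shows that its radial derivative vanishes.
\end{proof}

\section{Singularities of entire minimizers}

If $\beta=\infty$, then $Q=U(u)$ for some $u\in H^1_{\rm loc}(\overline{\R^3_+};\Sph^2)$, unique up to sign, because $H^1$ line fields on simply connected domains are orientable \cite[Theorem 2]{BZ11}. In that case
\begin{equation}\label{lift}
F(Q;B)=s_0^2\Big(\int_{B\cap\R^3_+}|\nabla u|^2+\mu s_1\int_{B\cap\Sigma}u_3^2\Big).
\end{equation}
Minimality of $Q$ and of $u$ are equivalent. Indeed, a competitor for $Q$ can be lifted on a larger half ball, and the lift equals $u$ or $-u$ on the outer shell.

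\begin{lem}[\bf Minimizing cones]\label{lem:cones}
Let $Q$ be a nonconstant $0$-homogeneous entire minimizer.
\begin{itemize}
\item[(1).] If the weights are $(\infty,\infty)$, then $Q$ is a half hedgehog and $\Theta=4\pi s_0^2$.
\item[(2).] If the weights are $(0,\infty)$, then $Q$ is a foot and $\Theta=\pi s_0^2/2$.
\item[(3).] The weights cannot be $(\infty,0)$.
\end{itemize}
\end{lem}
\begin{proof}
(1). The lift $u$ is a nonconstant $0$-homogeneous minimizer of the Dirichlet energy under the constraint $u_3=0$ on $\Sigma$. Extend it by $u(x^\star)=u(x)^\star$. Tai--Yu \cite[Section 6.2]{TY26} prove that the extension restricts to a harmonic map of $\Sph^2$ of degree $\pm1$, whose energy density has center of mass zero. Such a map is an isometry \cite[Section VII]{BCL86}. It commutes with the reflection, so it belongs to $\mathbb G$.

The conclusion is stated in \cite{TY26} up to a sign and a rotation about $e_3$. The reflection $u_2\mapsto-u_2$ preserves the energy and the constraint, so it must be allowed too. It gives the boojums of index $-1$.

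(2). The map $Q$ is bounded and harmonic. Its component orthogonal to $\mathcal W$ is constant on $\Sigma$, hence everywhere. So $Q$ has the form \eqref{foot} for some bounded harmonic $w:\R^3_+\to\R^2$, which minimizes the Dirichlet energy under the constraint $|w|=1$ on $\Sigma$. By \cite[Theorem 3.6]{MP20}, this means that its trace is a minimizing $\frac12$-harmonic map. By \cite[Theorem 1.4]{MP20}, every nonconstant $0$-homogeneous minimizing $\frac12$-harmonic map from $\R^2$ to $\Sph^1$ equals $A'x'/|x'|$ with $A'\in\mathrm O(2)$. The bounded harmonic extension of this map is $A'x'/(|x|+x_3)$. It sends $S^+$ conformally onto the unit disk, which gives the value of $\Theta$.

(3). The even extension of $u$ restricts to a weakly harmonic map of $\Sph^2$, which is smooth by \cite{H90}. Being even, it has degree zero. A harmonic map of $\Sph^2$ of degree zero is constant.
\end{proof}

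\begin{prop}\label{prop:sing}
Let $Q$ be an entire minimizer.
\begin{itemize}
\item[(1).] Suppose the weights are $(\infty,\infty)$ or $(0,\infty)$, and $\xi$ is a singular point. Then $\xi\in\Sigma$, and $Q(\xi+\cdot)$ is a half hedgehog or a foot, respectively.
\item[(2).] If the weights are $(\infty,\mu)$ with $0<\mu<\infty$, there is no singular point.
\end{itemize}
\end{prop}
\begin{proof}
\step{Step 1. Interior points.} If $\beta=0$, then $Q$ is harmonic and has no interior singularity. Let $\beta=\infty$ and $0<\mu\le\infty$, and suppose that $\xi$ is singular with $\xi_3>0$. Let $\widetilde Q$ be the even extension of $Q$, and consider the measure
\[
m=\tfrac12|\nabla\widetilde Q|^2\,dx+2\mu g(Q)\,\mathscr H^2|_\Sigma.
\]
For $Y\in C^1_c(\R^3;\R^3)$, the field $Y(x)+Y(x^\star)^\star$ is tangent to $\Sigma$; this device is taken from \cite{GJ86}. The corresponding inner variation gives
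\[
\int_{\R^3}\Big(\tfrac12|\nabla\widetilde Q|^2\dv Y-\p_i\widetilde Q\cdot\p_j\widetilde Q\,\p_iY_j\Big)+2\mu\int_\Sigma g(Q)\dv'Y'=0.
\]
Take $Y=\phi(r)(x-\xi)$, where $r=|x-\xi|$, $\phi\ge0$ and $\phi'\le0$. On $\Sigma$,
\[
\dv'Y'=2\phi+\phi'\,(r^2-\xi_3^2)/r\ge\phi+r\phi'.
\]
Hence $\int(\phi+r\phi')\,dm\le\int r\phi'|\p_r\widetilde Q|^2$. Letting $\phi$ approximate characteristic functions, we obtain
\[
\frac{m(B_t(\xi))}t-\frac{m(B_s(\xi))}s\ge\int_{B_t(\xi)\setminus B_s(\xi)}\frac{|\p_r\widetilde Q|^2}r\qquad\text{for }0<s<t.
\]
As $s\to0$, the second quotient tends to $8\pi s_0^2$, since interior tangent maps of the lift $u$ are hedgehogs \cite{SU82,BCL86}. As $t\to\infty$, the first quotient tends to $2\Theta(\infty)$. Blow-downs of $Q$ have weights $(\infty,\infty)$, so $2\Theta(\infty)\le8\pi s_0^2$ by Lemma \ref{lem:cones}.

It follows that $(x-\xi)\cdot\nabla\widetilde Q=0$. By evenness, $(x-\xi^\star)\cdot\nabla\widetilde Q=0$ as well. So $\widetilde Q$ depends only on the angle around the vertical line through $\xi$. Such a map has locally finite energy only if it is constant, a contradiction.

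\step{Step 2. Boundary points.} Let $\xi\in\Sigma$ be singular. A blow-up at $\xi$ is a nonconstant cone. In case (2) its weights are $(\infty,0)$, which is impossible. In case (1), blow-ups and blow-downs are nonconstant cones with the same weights as $Q$. By Lemma \ref{lem:cones} they have the same density. Lemma \ref{lem:mono} then shows that $Q(\xi+\cdot)$ is $0$-homogeneous, and Lemma \ref{lem:cones} identifies it.
\end{proof}

\section{Rigidity of the virtual hedgehog}\label{sec:rigid}

In this section we prove the ``only if'' part of Item (1) in Theorem \ref{thm:weak}. After a dilation, the coefficient of the surface term is $1$. By \eqref{lift} and Proposition \ref{prop:sing}, $u$ is locally H\"older continuous on $\overline{\R^3_+}$. By standard elliptic regularity it is a smooth solution of
\begin{equation}\label{RP}
\Delta u+|\nabla u|^2u=0\quad\text{in }\R^3_+,\qquad \p_3u=u_3(e_3-u_3u)\quad\text{on }\Sigma.
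\end{equation}
The problem is invariant under $u\mapsto Au$ for $A\in\mathbb G$.

\step{Step 1. Blow-down.} Since $u$ is nonconstant, $\Theta(\infty)>0$. By Lemmas \ref{lem:blow} and \ref{lem:cones}, every sequence $r_k\to\infty$ has a subsequence along which $u(r_k\,\cdot)\to A\hat x$ uniformly on $\mathbb A$, for some $A\in\mathbb G$. The convergence holds in $C^1(\mathbb A)$. This follows from Proposition \ref{prop:reg}, combined with interior estimates away from $\Sigma$ and with Lemma \ref{lem:robin} near $\Sigma$.

The sign of $u_3(re_3)$ is constant for large $r$, so we may assume that $A_{33}=1$ for all these limits. The boundary condition then gives
\begin{equation}\label{u3}
ru_3=\frac{r\,\p_3u_3}{1-u_3^2}\longrightarrow1\qquad\text{uniformly on $\p D_r$ as $r\to\infty$.}
\end{equation}

\step{Step 2. The rate of convergence.} Put $v_r=u(r\,\cdot)|_{S^+}$ and
\[
\mathsf T(r)=\int_{S_r^+}|\nabla_Su|^2,\qquad \mathsf N(r)=\int_{S_r^+}|\p_ru|^2,\qquad \mathsf P(r)=\int_{\p D_r}u_3^2,\qquad \mathsf W=\mathsf T-\mathsf N+\mathsf P.
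\]
By Step 1, $\mathsf T\to4\pi$, $\mathsf N\to0$ and $r\mathsf P\to2\pi$. The tensor $\mathbb T_{ij}=|\nabla u|^2\delta_{ij}-2\p_iu\cdot\p_ju$ is divergence free and has trace $|\nabla u|^2$. On $\Sigma$ we have $(\mathbb Tx)_3=-x'\cdot\nabla'(u_3^2)$, by \eqref{RP}. Integrating $\dv(\mathbb Tx)$ over $B_r^+$ gives
\begin{equation}\label{poho}
\int_{B_r^+}|\nabla u|^2+2\int_{D_r}u_3^2=r\mathsf W(r).
\end{equation}
Differentiation yields $r\mathsf W'=2\mathsf N+\mathsf P$. Since $\mathsf W\to4\pi$, the function $\mathsf J(r)=\int_r^\infty\mathsf N(t)\,dt/t$ is finite, and
\begin{equation}\label{Tasym}
\mathsf T=\mathsf W+\mathsf N-\mathsf P=4\pi-2\mathsf J+\mathsf N-\frac{4\pi}r+o(1/r).
\end{equation}

On the other hand, $\mathsf T$ is at least twice the absolute value of the signed area covered by $v_r$. Let $\varphi$ be the azimuthal angle on the target sphere. The area form equals $d[(1-y_3)\,d\varphi]$ away from the south pole, which $v_r$ avoids for large $r$. By Stokes' theorem, Step 1 and \eqref{u3},
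\[
\mathsf T\ge2\Big|\int_{\p S^+}\big(1-(v_r)_3\big)\,d(\varphi\circ v_r)\Big|=4\pi-\frac{4\pi}r+o(1/r).
\]
Comparing with \eqref{Tasym}, we find $2\mathsf J\le\mathsf N+o(1/r)=-r\mathsf J'+o(1/r)$. That is, $(r^2\mathsf J)'\le o(1)$, and hence
\begin{equation}\label{J}
\mathsf J(r)=o(1/r).
\end{equation}

For $r\le t\le2r$, the Cauchy--Schwarz inequality gives $\|v_t-v_r\|_{L^2(S^+)}\le\sqrt{\mathsf J(r)}$. Summing over dyadic scales, we see that $v_r$ converges in $L^2(S^+)$ to a single limit $A\hat x$. Replacing $u$ by $A^{-1}u$, we may assume that $A=\mathbf I_3$. Then $w_r=v_r-\hat x$ satisfies $\|w_r\|_{L^2(S^+)}^2=o(1/r)$.

For any smooth $v:\overline{S^+}\to\R^3$ we have $\nabla_S\hat x\cdot\nabla_Sv=\dv_Sv$ and
\begin{equation}\label{divS}
\int_{S^+}\dv_Sv=2\int_{S^+}v\cdot\hat x-\int_{\p S^+}v_3.
\end{equation}
Since $2v_r\cdot\hat x=2-|w_r|^2$, it follows from \eqref{u3}, \eqref{Tasym} and \eqref{J} that
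\[
\int_{S^+}|\nabla_Sw_r|^2=\mathsf T-4\pi+2\int_{S^+}|w_r|^2+2\int_{\p S^+}(v_r)_3=\mathsf N+o(1/r).
\]
By \eqref{J}, there is a sequence $r_j\to\infty$ such that
\begin{equation}\label{goodr}
r_j\mathsf N(r_j)\to0,\qquad r_j\|w_{r_j}\|^2_{H^1(S^+)}\to0.
\end{equation}

\step{Step 3. The identity.} Let $\mathsf e$ be the symmetric part of $\nabla u$, and put
\[
\mathsf L=(\dv u)^2-\tr\big((\nabla u)^2\big)=\dv\big(u\dv u-(u\cdot\nabla)u\big).
\]
Since $u\cdot\mathsf eu=0$, we have Lin's inequality \cite{L87} in the form
\begin{equation}\label{lin}
|\nabla u|^2-\mathsf L=2|\mathsf e|^2-(\dv u)^2=2\Big|\mathsf e-\frac{\dv u}2(\mathbf I_3-u\otimes u)\Big|^2.
\end{equation}
Consider the nonnegative, nondecreasing function
\[
\mathcal I(r)=\int_{B_r^+}\big(|\nabla u|^2-\mathsf L\big)+\int_{D_r}\sum_{i=1}^2\big|\p_iu-u_3(e_i-u_iu)\big|^2.
\]
The boundary integrand expands to
\begin{equation}\label{square}
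|\nabla'u|^2-2u_3\dv'u'+u_3^2+u_3^4.
\end{equation}
We now express $\mathcal I(r)$ through integrals over $S_r^+$ and $\p D_r$. First, the divergence theorem gives
\begin{equation}\label{null}
\int_{B_r^+}\mathsf L=r\,\mathsf m(v_r)-2\int_{D_r}u_3\dv'u'+\int_{\p D_r}u_3\,u\cdot\hat x,
\end{equation}
where
\[
\mathsf m(v)=\int_{S^+}\Big((v\cdot\hat x)\dv_Sv-\hat x\cdot(v^{\rm tan}\cdot\nabla_S)v\Big)
\]
and $v^{\rm tan}$ is the tangential part of $v$. The normal derivatives cancel on both parts of the boundary. Second, we integrate $\dv(\mathbb Te_3)=0$ over $B_r^+$, using $|\p_3u|^2=u_3^2-u_3^4$ on $\Sigma$. This gives
\begin{equation}\label{vert}
\int_{D_r}\big(|\nabla'u|^2-u_3^2+u_3^4\big)=\mathsf V(r):=\int_{S_r^+}\big(|\nabla u|^2\hat x_3-2\p_3u\cdot\p_ru\big).
\end{equation}
When we combine \eqref{poho} with \eqref{square}--\eqref{vert}, all integrals over $B_r^+$ and $D_r$ cancel. With the quadratic form $\mathsf q(v)=\int_{S^+}|\nabla_Sv|^2-\mathsf m(v)$, we obtain
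\begin{equation}\label{identity}
\mathcal I(r)=r\,\mathsf q(v_r)-r\mathsf N(r)+r\mathsf P(r)-\int_{\p D_r}u_3\,u\cdot\hat x+\mathsf V(r).
\end{equation}

\step{Step 4. The flux vanishes.} We have $\mathsf q(\hat x)=0$. By \eqref{divS},
\[
\mathsf q(\hat x+w)=\int_{S^+}\big(\dv_Sw-2w\cdot\hat x\big)+\mathsf q(w)=-\int_{\p S^+}w_3+\mathsf q(w).
\]
Moreover $|\mathsf q(w)|\le C\|w\|^2_{H^1}$. So \eqref{u3} and \eqref{goodr} give $r_j\mathsf q(v_{r_j})\to-2\pi$. By Step 1, $\mathsf V(r)\to\int_{S^+}2\hat x_3=2\pi$. Along $r_j$, the five terms on the right of \eqref{identity} therefore tend to
\[
-2\pi,\qquad0,\qquad2\pi,\qquad-2\pi,\qquad2\pi.
\]
Thus $\mathcal I(r_j)\to0$, and so $\mathcal I\equiv0$.

\step{Step 5. Integration.} On $\Sigma$ we now have $\p_iu=u_3(e_i-u_iu)$ for $i=1,2$. Where $u_3>0$, this gives $\p_i(u_k/u_3)=\delta_{ik}$ for $i,k=1,2$. The set $\{u_3>0\}\cap\Sigma$ is nonempty by \eqref{u3}. On one of its components we get
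\[
u=\frac{(x'-\xi',1)}{\sqrt{1+|x'-\xi'|^2}}\qquad\text{for some }\xi'\in\R^2.
\]
The third component of this expression never vanishes, so that component is all of $\Sigma$.

In the bulk, the right side of \eqref{lin} vanishes. Hence $(u\cdot\nabla)u=2\mathsf eu=0$, so the integral curves of $u$ are straight lines along which $u$ is constant. Those starting on $\Sigma$ lie on the rays from $\xi=(\xi',-1)$, and they fill $\R^3_+$. Therefore $u=(x-\xi)/|x-\xi|$. Undoing the dilation gives $\xi_3=-1/s_1$. \qed

\section{Bubbling analysis at boojums}

Fix $0<\eta\le\eta_0$ and a minimizer $Q$ of $\E_{L,\ell}$. Call $x\in\Omega$ \emph{bad} if $\dist(Q(x),\N)>\eta$, and call $x\in\p\Omega$ \emph{bad} if $\dist(Q(x),\M_x)>\eta$. Every point of $\mathscr D(Q)$ is bad.

If $Q$ is $\eta$-close to a half hedgehog at $(y,r)$, then the shell $\{r/2\le|x-y|\le2r\}$ contains no bad point, and the index on its boundary circles is $\pm1$. If $Q$ is $\eta$-close to a foot, then the shell contains no bad boundary point, and the index is $\pm\frac12$.

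\subsection{Following a defect across scales}

\begin{lem}\label{lem:univ}
There are $r_1\in(0,r_\Omega]$ and $\varrho_1>0$, depending on $\Omega$, such that $\Theta_y(r)\le5\pi s_0^2$ for all $y\in\p\Omega$ and $r\le r_1$, provided that $\varrho\le\varrho_1$.
\end{lem}
\begin{proof}
Otherwise there are minimizers with $\varrho_k\le k^{-2}$ and points $y_k$ such that $\Theta_{y_k}(t_k)>5\pi s_0^2$ for some $t_k\le1/k$. By Lemma \ref{lem:mono}, $\liminf\Theta_{y_k}(1/k)\ge5\pi s_0^2$. Blowing up at the scale $1/k$ gives an entire minimizer with weights $(\infty,\infty)$ and $\Theta(1)\ge5\pi s_0^2$. But $\Theta(1)\le\Theta(\infty)\le4\pi s_0^2$ by Lemma \ref{lem:cones}.
\end{proof}

\begin{lem}\label{lem:one}
For every $\Lambda>0$ there are $R>1$ and $\delta\in(0,1)$, depending only on $\eta$, $\Lambda$ and the material constants, with the following property. Suppose that $r_*\le r_\Omega$ and that $\Theta_y(r)\le\Lambda$ for all $y\in\p\Omega$ and $r\le r_*$.
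\begin{itemize}
\item[(1).] Let $x$ be bad, with nearest boundary point $y$. Then $Q$ is $\eta$-close to a half hedgehog at $(y,r)$ whenever $\max\{R\varrho,|x-y|\}\le r\le\delta r_*$.
\item[(2).] Let $y\in\p\Omega$ be bad. Then $Q$ is $\eta$-close to a foot at $(y,r)$ whenever $R\ell\le r\le\delta\min\{L,r_*\}$. Moreover, $\mathscr D(Q)\cap\{r/2<|x-y|<2r\}$ is a $C^1$ curve that meets each sphere about $y$ in this shell exactly once, within an angle $\eta$ of the inner normal.
\end{itemize}
\end{lem}
\begin{proof}
If one of the statements fails for $R=k$ and $\delta=1/k$, for every $k$, we apply Lemma \ref{lem:blow} to the counterexamples at $(y_k,r_k)$.

(1). The limit has weights $(\infty,\infty)$. The rescaled bad points converge to some $\xi=te_3$ with $0\le t\le1$. If $\xi$ were not singular, the convergence near $\xi$ would be uniform, to a continuous $\N$-valued map with boundary values in $\M$. This contradicts badness. By Proposition \ref{prop:sing}, $\xi=0$ and the limit is a half hedgehog. It has no singular point in $\mathbb A$, so the convergence is uniform on $\mathbb A$. This is a contradiction.

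(2). Now the limit has weights $(0,\infty)$. As before the origin is singular, the limit is a foot, and the convergence is uniform on $\mathbb A$. In particular, the rescaled disclination sets in $\mathbb A$ approach the vertical axis. Before flattening, the rescaled maps have Laplacian $O(r_k^2/L_k^2)$, so they converge in $C^1$ on compact subsets of the open half-space.

Near $-\frac12U(e_3)$, the condition $\lambda_1=\lambda_2$ defines the submanifold $\{tU(n):t<0,\ n\in\Sph^2\}$. Its normal space at that point is $\mathcal W$. Along the axis, the horizontal differential of the foot is an isomorphism onto $\mathcal W$. By the implicit function theorem, for large $k$ the disclination set in the shell is a $C^1$ curve, which converges in $C^1$ to the axis. This is again a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:core}]
Take $R$ and $\delta$ from Lemma \ref{lem:one} with $\Lambda=5\pi s_0^2$. Let $r_*=r_1$ and $r_0=\min\{\delta r_1/2,\varrho_1\}$.

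\step{Items (1) and (2).} Let $x$ be a bad point in the collar, with nearest boundary point $y$. If $|x-y|\ge R\varrho$, then Lemma \ref{lem:one} with $r=|x-y|$ shows that $x$ is not bad. So $|x-y|<R\varrho$, and $Q$ is $\eta$-close to a half hedgehog at $(y,r)$ for all $r\in[R\varrho,2r_0]$. In particular, no bad point lies at a distance between $R\varrho/2$ and $4r_0$ from $y$.

Let $Z$ be a maximal $r_0$-separated set of such points $y$. Item (2) holds. Every bad point in the collar is within $2r_0$ of some $z\in Z$, and hence
\begin{equation}\label{half}
\text{every bad point in the collar lies in }\bigcup_{z\in Z}B_{R\varrho/2}(z).
\end{equation}
This proves Item (1).

\step{Item (3).} Let $L_k,\ell_k\to0$, and let $Q^*$ be a weak $H^1$ limit of minimizers $Q^k$. We argue as in \cite[Proposition 3.2]{TY26}. The map $Q^*$ is $\N$-valued with trace in $\M_x$. Every map $P$ of this kind satisfies $\E_{L_k,\ell_k}(Q^k)\le\frac12\int|\nabla P|^2$. So $Q^*$ is minimizing. Taking $P=Q^*$ shows that the convergence is strong and that the potential terms tend to zero. Proposition \ref{prop:reg} then gives uniform convergence near each nonsingular point.

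The sets $Z_k$ are $r_0$-separated, so we may assume that they converge. Each point of $Z_k$ is within $R\varrho_k$ of a bad point. By uniform convergence, every limit point is therefore singular.

Conversely, let $z\in\p\Omega$ be singular for $Q^*$. Choose $r_k\to0$ so slowly that $\varrho_k/r_k\to0$ and $r_k^{-1}\|\nabla(Q^k-Q^*)\|^2_{L^2}\to0$. The blow-up of $Q^k$ at $(z,r_k)$ has weights $(\infty,\infty)$ and is singular at the origin, so it is a half hedgehog. For large $k$, the index on $\p B_{r_k}(z)\cap\p\Omega$ is thus nonzero, and the enclosed disk contains a bad point. By \eqref{half}, $\dist(z,Z_k)\to0$.
\end{proof}

\subsection{Core structure under weak anchoring}

\begin{proof}[\bf Proof of Theorem \ref{thm:weak}]
Suppose the approximation in Item (2) fails for $\kappa=1/k$, for every $k$, at points $z_k$. Apply Lemma \ref{lem:blow} at $(z_k,\ell_k)$, with $\Lambda=5\pi s_0^2$. The limit is an entire minimizer with weights $(\infty,1)$. It has no singular point by Proposition \ref{prop:sing}, so the convergence is locally uniform on $\overline{\R^3_+}$.

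By Item (2) of Theorem \ref{thm:core}, the limit has index $\pm1$ on $\p D_R$, so it is nonconstant. By \eqref{lift} and Section \ref{sec:rigid}, it is a virtual hedgehog. Since its index on $\p D_R$ is defined and nonzero, $|\xi'|<R$. This is a contradiction. The assertion about the collar follows from Item (1) of Theorem \ref{thm:core}, because $M\ge2R$ and $V$ is $\N$-valued.

It remains to prove the ``if'' part of Item (1). When $\Omega$ is a ball, $Z$ is nonempty by the Poincar\'e--Hopf theorem. The argument above then produces a virtual hedgehog that is an entire minimizer. All the others are obtained from it by horizontal translations and the action of $\mathbb G$.
\end{proof}

\subsection{Core structure under strong anchoring}

\begin{proof}[\bf Proof of Theorem \ref{thm:strong}]
We keep the constants $R,\delta$ from the proof of Theorem \ref{thm:core}. Here $\varrho=L\le r_1$.

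\step{Step 1. The feet.} Let $X$ be a maximal $\delta L$-separated set of bad boundary points. By Item (2) of Lemma \ref{lem:one}, $Q$ is $\eta$-close to a foot at $(p,r)$ for all $p\in X$ and $r\in[R\ell,\delta L]$. Every bad boundary point is within $\delta L$ of some $p\in X$, and therefore lies in $B_{R\ell/2}(p)$. This proves Item (1). Item (3) follows from the same lemma, since the curves in overlapping shells coincide.

The closed balls $\overline{B_{2R\ell}(p)}$ are disjoint. By \eqref{half}, each of them lies in a core. The index is additive, so the indices $\pm\frac12$ of the feet in a core add up to $\pm1$. Their number is therefore even and at least $2$. The upper bound follows from their separation. This proves Item (2).

\step{Step 2. The handles.} Fix a core $B=B_{RL}(z)$ and a foot $p$ in it. Put
\[
\mathscr D'=\big(\mathscr D(Q)\cap\overline B\big)\setminus\bigcup_{q\in X}B_{R\ell}(q).
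\]
This compact set meets neither $\p\Omega$ nor $\p B$. The condition $\lambda_1=\lambda_2$ is equivalent to
\[
6(\tr Q^3)^2=|Q|^6\qquad\text{and}\qquad\tr Q^3\le0.
\]
Since $Q$ is analytic in $\Omega$, the set $\mathscr D'$ is semianalytic. Compact semianalytic sets are triangulable \cite{Lo64}. So $\mathscr D'$ has finitely many components, each of them arcwise connected.

Suppose that no component meets both $\p B_{R\ell}(p)$ and another sphere $\p B_{R\ell}(q)$. Let $E_1$ be the union of $\overline{B_{R\ell}(p)}\cap\overline\Omega$ and the components that meet it. Let $E_2$ be the union of the other components, the other sets $\overline{B_{R\ell}(q)}\cap\overline\Omega$, and $\overline\Omega\setminus B$. Then $E_1$ and $E_2$ are disjoint compact sets that cover $\mathscr D(Q)$. Moreover,
\[
E_1\cap\p\Omega\subset\overline{B_{R\ell}(p)},\qquad E_2\cap\p\Omega\cap\overline{B_{2R\ell}(p)}=\varnothing.
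\]
We can thus find $\psi\in C^\infty(\overline\Omega;[0,1])$, equal to $1$ on $E_1$ and to $0$ on $E_2$, whose restriction to $\p\Omega$ is a nonincreasing function of $|x-p|$ that vanishes for $|x-p|\ge2R\ell$.

Let $t\in(0,1)$ be a regular value of both $\psi$ and $\psi|_{\p\Omega}$. Then $\{\psi=t\}$ is a compact surface that avoids $\mathscr D(Q)$. Its boundary is a single circle $\p B_s(p)\cap\p\Omega$ with $R\ell<s<2R\ell$. The director defines a real line bundle on this surface. The boundary circle is null-homologous modulo $2$, so the bundle is orientable along it. But the index on this circle is $\pm\frac12$, so it is not orientable there. This contradiction proves Item (4).
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:sym}]
Apply Lemma \ref{lem:one} with $\eta=\eta_0$, $\Lambda=\Lambda_\Omega$ and $r_*=r_\Omega$, and set $\delta_\Omega=\delta r_\Omega/R$. By the Poincar\'e--Hopf theorem, the spherical boundary component contains a bad point $y$. The circle $\gamma=\p B_{R\ell}(y)\cap\p\Omega$ contains no bad point and has index $\pm\frac12$. So the director is not orientable along $\gamma$.

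Suppose $Q$ is axially symmetric. Then the union of the orbits through $\gamma$ contains no bad point, and the director is continuous on it. This union is a zone of the surface of revolution, within which $\gamma$ is homotopic to a multiple of an orbit. Along an orbit the director is orientable, because we can transport a unit eigenvector by the rotations. This is a contradiction.
\end{proof}

\appendix
\section{Energy monotonicity and a boundary estimate}

\begin{lem}[\bf Energy monotonicity]\label{lem:mono}
Let $Q$ be an $\omega$-minimizer on $B_\rho^+$, with $\omega\rho\le1$, and put
\[
d(t)=\int_{S_t^+}\big(|\p_rQ|^2+\beta f_B(Q)\big)+\mu\int_{\p D_t}g(Q).
\]
Then, for $0<s<r\le\rho$,
\[
\Theta(s)+\int_s^r\frac{d(t)}{2t}\,dt\le\Theta(r)+2\omega r\,(1+\Theta(r)).
\]
The same holds on whole balls, with the boundary terms omitted.
\end{lem}
\begin{proof}
Let $m(t)=F(Q;B_t)$. For a.e.\ $t$, the $0$-homogeneous extension of $Q|_{S_t^+}$ has energy
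\[
\frac t2\int_{S_t^+}|\nabla_SQ|^2+\frac t3\,\beta\int_{S_t^+}f_B(Q)+\frac t2\,\mu\int_{\p D_t}g(Q)\le tm'(t)-\frac t2d(t).
\]
Inserting it in \eqref{almost} gives $tm'\ge(1-\omega t)m-\omega t^2+\frac t2d$. Therefore $\big(e^{\omega t}(1+\Theta)\big)'\ge d/(2t)$. Integrate, and use $e^{\omega r}\le1+2\omega r$.
\end{proof}

\begin{lem}[\bf Uniform estimate for the anchoring condition]\label{lem:robin}
Let $u$ be a smooth harmonic map from $\overline{B_1^+}$ to $\Sph^2$ with $\p_3u=\sigma u_3(e_3-u_3u)$ on $D_1$, where $\sigma>0$. Suppose that $|u_3|\le\frac12$ and $\|u\|_{C^\alpha}\le M$. Then $\|u\|_{C^{1,\alpha}(B^+_{1/8})}\le C(M,\alpha)$, independently of $\sigma$.
\end{lem}
\begin{proof}
Write $u=(\cos\chi\cos\varphi,\cos\chi\sin\varphi,\sin\chi)$ with $|\chi|\le\pi/6$. Then
\[
\dv(\cos^2\chi\,\nabla\varphi)=0,\qquad\Delta\chi=-\sin\chi\cos\chi\,|\nabla\varphi|^2,
\]
with $\p_3\varphi=0$ and $\p_3\chi=\frac\sigma2\sin2\chi$ on $D_1$. Schauder estimates bound $\varphi$ in $C^{1,\alpha}(B^+_{3/4})$, and hence bound $\Delta\chi$ in $C^\alpha(B_{3/4}^+)$.

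Suppose a function $z$ satisfies $|z|,|\Delta z|\le m$ in $B^+_{1/2}$, and $\p_3z=kz$ on $D_{1/2}$ with a coefficient $k\ge\sigma/2$. For $y\in D_{1/4}$, consider
\[
\zeta(x)=16m\big(|x'-y'|^2-3x_3^2+4x_3+8/\sigma\big)\qquad\text{on }y+B^+_{1/4}.
\]
We have $\Delta\zeta\le-m$. Also $\zeta\ge m$ on the curved boundary, and $-\p_3\zeta+k\zeta\ge0$ on the flat boundary. The maximum principle gives $|z(y)|\le128m/\sigma$.

Apply this to $z=\chi$, and to $z=\chi(\cdot+h)-\chi$ for horizontal $h$ with $|h|\le\frac14$. In both cases $k\ge\sigma/2$, because $\cos2t\ge\frac12$ for $|t|\le\pi/6$. In the second case $m=C|h|^\alpha$. Hence $\p_3\chi=\frac\sigma2\sin2\chi$ is bounded in $C^\alpha(D_{1/4})$, independently of $\sigma$. Schauder estimates for the Neumann problem complete the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABG20} S.~Alama, L.~Bronsard, and D.~Golovaty. Thin film liquid crystals with oblique anchoring and boojums. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020).
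\bibitem{BZ11} J.~M.~Ball and A.~Zarnescu. Orientability and energy minimization in liquid crystal models. \emph{Arch. Ration. Mech. Anal.} 202 (2011).
\bibitem{BCL86} H.~Brezis, J.-M.~Coron, and E.~H.~Lieb. Harmonic maps with defects. \emph{Comm. Math. Phys.} 107 (1986).
\bibitem{BCS25} L.~Bronsard, A.~Colinet, and D.~Stantejsky. Minimizing harmonic maps on the unit ball with tangential anchoring. arXiv:2501.11565.
\bibitem{CL22} A.~Contreras and X.~Lamy. Singular perturbation of manifold-valued maps with anisotropic energy. \emph{Anal. PDE} 15 (2022).
\bibitem{CLR18} A.~Contreras, X.~Lamy, and R.~Rodiac. On the convergence of minimizers of singular perturbation functionals. \emph{Indiana Univ. Math. J.} 67 (2018).
\bibitem{DMP21} F.~Dipasquale, V.~Millot, and A.~Pisante. Torus-like solutions for the Landau--de Gennes model. Part I. \emph{Arch. Ration. Mech. Anal.} 239 (2021).
\bibitem{DG96} F.~Duzaar and J.~F.~Grotowski. A mixed boundary value problem for energy minimizing harmonic maps. \emph{Math. Z.} 221 (1996).
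\bibitem{FG05} J.-B.~Fournier and P.~Galatola. Modeling planar degenerate wetting and anchoring in nematic liquid crystals. \emph{Europhys. Lett.} 72 (2005).
\bibitem{GJ86} M.~Gr\"uter and J.~Jost. Allard type regularity results for varifolds with free boundaries. \emph{Ann. Scuola Norm. Sup. Pisa} (4) 13 (1986).
\bibitem{H90} F.~H\'elein. R\'egularit\'e des applications faiblement harmoniques entre une surface et une sph\`ere. \emph{C. R. Acad. Sci. Paris S\'er. I} 311 (1990).
\bibitem{HY26} Y.~Huang and Y.~Yu. Biaxial disclinations around a spherical colloid. arXiv:2601.12065.
\bibitem{L87} F.-H.~Lin. A remark on the map $x/|x|$. \emph{C. R. Acad. Sci. Paris S\'er. I} 305 (1987).
\bibitem{LSTS13} Q.~Liu, B.~Senyuk, M.~Tasinkevych, and I.~I.~Smalyukh. Nematic liquid crystal boojums with handles on colloidal handlebodies. \emph{Proc. Natl. Acad. Sci. USA} 110 (2013).
\bibitem{Lo64} S.~\L ojasiewicz. Triangulation of semi-analytic sets. \emph{Ann. Scuola Norm. Sup. Pisa} (3) 18 (1964).
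\bibitem{L88} S.~Luckhaus. Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. \emph{Indiana Univ. Math. J.} 37 (1988).
\bibitem{M10} A.~Majumdar. Equilibrium order parameters of nematic liquid crystals in the Landau--de Gennes theory. \emph{European J. Appl. Math.} 21 (2010).
\bibitem{MZ10} A.~Majumdar and A.~Zarnescu. Landau--de Gennes theory of nematic liquid crystals: the Oseen--Frank limit and beyond. \emph{Arch. Ration. Mech. Anal.} 196 (2010).
\bibitem{MP20} V.~Millot and M.~Pegon. Minimizing $1/2$-harmonic maps into spheres. \emph{Calc. Var. Partial Differential Equations} 59 (2020). Theorem numbers refer to arXiv:1901.05790.
\bibitem{MP10} V.~Millot and A.~Pisante. Symmetry of local minimizers for the three-dimensional Ginzburg--Landau functional. \emph{J. Eur. Math. Soc.} 12 (2010).
\bibitem{M58} C.~B.~Morrey. On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I. \emph{Amer. J. Math.} 80 (1958).
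\bibitem{NZ13} L.~Nguyen and A.~Zarnescu. Refined approximation for minimizers of a Landau--de Gennes energy functional. \emph{Calc. Var. Partial Differential Equations} 47 (2013).
\bibitem{PS04} P.~Prinsen and P.~van der Schoot. Continuous director-field transformation of nematic tactoids. \emph{Eur. Phys. J. E} 13 (2004).
\bibitem{RB95} J.~Rudnick and R.~Bruinsma. Shape of domains in two-dimensional systems: virtual singularities and a generalized Wulff construction. \emph{Phys. Rev. Lett.} 74 (1995).
\bibitem{SU82} R.~Schoen and K.~Uhlenbeck. A regularity theory for harmonic maps. \emph{J. Differential Geom.} 17 (1982).
\bibitem{TY23} H.~M.~Tai and Y.~Yu. Pattern formation in Landau--de Gennes theory. \emph{J. Funct. Anal.} 285 (2023).
\bibitem{TY26} H.~M.~Tai and Y.~Yu. Planar degenerate anchoring in Landau--de Gennes energy. arXiv:2602.17233.
\bibitem{TST12} M.~Tasinkevych, N.~M.~Silvestre, and M.~M.~Telo da Gama. Liquid crystal boojum-colloids. \emph{New J. Phys.} 14 (2012).
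\bibitem{T97} J.~F.~Toland. The Peierls--Nabarro and Benjamin--Ono equations. \emph{J. Funct. Anal.} 145 (1997).
\bibitem{VL83} G.~E.~Volovik and O.~D.~Lavrentovich. Topological dynamics of defects: boojums in nematic drops. \emph{Sov. Phys. JETP} 58 (1983).
\bibitem{Y20} Y.~Yu. Disclinations in limiting Landau--de Gennes theory. \emph{Arch. Ration. Mech. Anal.} 237 (2020).
\end{thebibliography}

\end{document}
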